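\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumitem,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{setup}[lemma]{Set-up}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
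\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}

\title{On the rank of free pro-$p$ extensions of totally imaginary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Leopoldt's conjecture predicts that a free pro-$p$ extension of a number field $K$ has rank at most $r_2+1$. We prove this bound unconditionally when $K$ is totally imaginary, $p$ is odd, and no $p$-adic place of $K$ carries more than half of the degree. This covers every totally imaginary Galois field with at least two primes above $p$. The same bound holds for the deficiency of any finitely presented, finitely ramified pro-$p$ Galois group over $K$. No transcendence theory is used. A group violating the bound has a representation over a local field of characteristic $p$ with infinite image and unipotent inertia at $p$. We exclude such representations by counting automorphic forms on definite unitary groups.
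\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $K$ be a number field with $r_2$ complex places. Let $\rho_p(K)$ be the largest rank of a free pro-$p$ group that occurs as a Galois group over $K$. The basic question about this invariant is whether
\[
\rho_p(K)\overset{?}{\leq} r_2+1 .
\]
Equality holds for $p$-rational fields, so no better general bound is possible. Yamagishi gave a conditional answer.

\begin{theorem*}[Yamagishi \cite{Yam}]
If the weak Leopoldt conjecture holds for every $\Z_p$-extension of $K$, then $\rho_p(K)\leq r_2+1$.
\end{theorem*}

See \cite{LN} for the relation between $\rho_p(K)$ and Greenberg's conjectures. Passing to the abelianization gives $\rho_p(K)\leq r_2+1+\delta$, where $\delta$ is the Leopoldt defect. For totally imaginary $K$, Waldschmidt's theorem \cite{Wal} gives $\delta\leq (r_2-1)/2$. For general fields, the transcendence bounds known to us all exceed the expected one by a positive proportion of the degree.

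In this article we prove the expected bound for totally imaginary fields, under a condition on the decomposition of $p$. We use representations of large dimension in place of characters. There are two inputs. The first belongs to invariant theory: if two subgroups of a pro-$p$ group need fewer generators than its deficiency allows, then both become unipotent in some representation with infinite image in characteristic $p$. We apply this after dividing the $p$-adic places into two sets of nearly equal degree, which is the origin of the number $[K:\Q]/2$. The second input is arithmetic and says that no such Galois representation exists.

\subsection{Setting: pro-$p$ Galois groups with finite ramification}
Throughout, $p$ is an odd prime and $K$ is a number field of degree $d$. For $v\mid p$, put $d_v=[K_v:\Q_p]$. For a finite set $S$ of places, $G_{K,S}$ is the Galois group of the maximal extension unramified outside $S$ and $\infty$. The \emph{deficiency} $\df(\GG)$ of a finitely presented pro-$p$ group $\GG$ is the maximum of $g-r$ over its presentations with $g$ generators and $r$ relations. For a pro-$p$ quotient $\GG$ of $G_{K,S}$, we consider the following hypothesis.
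\begin{enumerate}[label=(\textsc{Dec}),leftmargin=4em]
\item\label{dec} If $v\mid p$ and $d_v>d/2$, then the decomposition group at $v$ is a proper subgroup of $\GG$.
\end{enumerate}
For free groups we use instead a hypothesis on $K$ alone.
\begin{enumerate}[label=(\textsc{Loc}),leftmargin=4em]
\item\label{loc} If $v\mid p$ and $d_v>d/2$, then $\mu_p\subset K_v$.
\end{enumerate}
At most one place has $d_v>d/2$. If there is none, both hypotheses are empty.

\subsection{Main Results}

\begin{Theorem}\label{thm:free}
Let $K$ be totally imaginary and suppose that \ref{loc} holds. Then $\rho_p(K)\leq r_2+1$.
\end{Theorem}

If $K/\Q$ is Galois, then \ref{loc} holds as soon as $K$ has two primes above $p$. It therefore holds for all unramified $p$ when $\Gal(K/\Q)$ is not cyclic, and for all $p$ when $\Gal(K/\Q)$ is not solvable. Theorem \ref{thm:free} comes from a bound on deficiencies. For totally imaginary $K$, this bound is again the one implied by Leopoldt's conjecture.

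\begin{Theorem}\label{thm:def}
Let $K$ be any number field. Let $\GG$ be a finitely presented pro-$p$ quotient of $G_{K,S}$ satisfying \ref{dec}. Then $\df(\GG)\leq d/2+1$.
\end{Theorem}

The arithmetic input is the following statement.

\begin{proposition}\label{prop:fin}
Let $\KK$ be a local field of characteristic $p$ and let $\rho:G_{K,S}\to\GL_n(\KK)$ be continuous. If the inertia groups above $p$ act through elements of finite order, then $\rho$ has finite image.
\end{proposition}

Statements of this kind were conjectured by Boston \cite{Bos} for representations unramified at $p$, and by de Jong \cite{dJ} over function fields. Allen--Calegari \cite{AC} deduced cases from automorphy lifting when the residual image is large. See Luo \cite{Luo} for rank two. Our representations are residually trivial and have large dimension, so these results do not apply, and we include a full proof.

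That proof borrows from several sources. Patching at one-dimensional primes is due to Skinner--Wiles \cite{SW}. We patch determinants along an ultrafilter, as in Pan \cite{Pan} and Newton--Thorne \cite{NT}, and we patch the Galois groups themselves, as in Dotto--Thorne \cite{DT}. The use of congruences to high precision goes back to Khare \cite{Kha}. Thorne \cite{Th26} removed residual hypotheses in rank two by comparison with auxiliary abelian varieties; we compare with the Dwork motives of \cite{BLGHT}. Tensoring with an induced character is Harris's trick \cite{Har,BLGGT}. Two further points are needed here. Exchanging two tensor factors lets us match local components at all bad places (Proposition \ref{prop:local}). A B\'ezoutian determinant \cite{SS} compensates for the unbounded ranks of the modules being patched (Proposition \ref{prop:bez}).

\begin{remark}
We do not settle the question for every pair $(K,p)$. Section \ref{sec:lim} describes what remains.
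\end{remark}

\tableofcontents

\section{Representations with two unipotent subgroups}

In this section we prove the group-theoretic input.

\begin{proposition}\label{prop:two}
Let $\GG$ be a pro-$p$ group presented by $g$ generators and $r$ relations. Let $H_1,H_2$ be closed subgroups, each topologically generated by $e$ elements, where $1\leq e\leq g-r-2$. Then there are a local field $\KK$ of characteristic $p$ and a continuous representation $\GG\to\GL_{2e}(\KK)$, with infinite image, in which $H_1$ and $H_2$ act unipotently.
\end{proposition}

\begin{proof}
Put $n=2e$. Let $X_1,\dots,X_g$ be generic $n\times n$ matrices over $\F_p$, on which $\GL_n$ acts by conjugation. Let $\mathcal I\subset\F_p[X]$ be the ring of invariants and let $\mathcal C$ be the algebra of equivariant polynomial maps to $M_n$. By geometric reductivity, $\mathcal I$ is finitely generated and $\mathcal C$ is a finite $\mathcal I$-module. Hence their completions for the degree satisfy $\widehat{\mathcal C}=\mathcal C\otimes_{\mathcal I}\widehat{\mathcal I}$. Sending the $l$-th generator to $1+X_l$ defines a continuous homomorphism $w\mapsto 1+[w]$ from the free pro-$p$ group to $\widehat{\mathcal C}^\times$. The linear term of $[w]$ is an $\F_p$-combination of the $X_l$.

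Let $w_1,\dots,w_r$ be the relators and let $h_{i,1},\dots,h_{i,e}$ lift generators of $H_i$. Put $P=\widehat{\mathcal I}[[t]]$ and $\mathcal A=\F_p[X]\otimes_{\mathcal I}P$. By flatness, $P$ is the ring of invariants of $\mathcal A$. Consider the following matrices over $\mathcal A$:
\[
W_l=[w_l]+tX_l\quad(l\leq r),\qquad U_{i,l}=[h_{i,l}]+tX_{r+l}\quad(i=1,2,\ l\leq e).
\]
Let $Z\subset\Spec\mathcal A$ be the locus where all $W_l$ vanish and, for each $i$, all products of $n$ of the $U_{i,l}$ vanish. It is closed and $\GL_n$-stable, so its image $\overline Z$ in $\Spec P$ is closed \cite[Appendix to Chapter 1]{GIT}.

\begin{claim}
$\overline Z\cap\{t=0\}$ has positive dimension.
\end{claim}

\begin{proof}[Proof of the claim]
Otherwise $\overline Z$ is finite over $\F_p[[t]]$. Put $L=\F_p((t))$ and work in the $\mathcal A$-algebra $L[[X]]$. Consider all entries of the $W_l$, the entries of the $U_{1,l}$ on and below the diagonal, and the entries of the $U_{2,l}$ above the diagonal. Together with the entries of $X_{r+e+1},\dots,X_g$, they form a coordinate system of $L[[X]]$, because the determinant of their linear terms is a monic polynomial in $t$. Setting them to zero leaves $L[[X_{r+e+1},\dots,X_g]]$. Now also set the $en$ diagonal entries of the $U_{2,l}$ to zero. Let $\Spec B$ be an irreducible component of the result, with its reduced structure. It has codimension at most $en$ and maps into $Z$.

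An invariant of positive degree maps to an element of the maximal ideal of $B$ that is algebraic over $L$, hence to zero. By the Hilbert--Mumford criterion, $X_{g-1}$ and $X_g$ are simultaneously strictly triangularizable at every point of $\Spec B$. Such pairs form a variety of dimension at most $3n(n-1)/2$. Its codimension is thus at least $n(n+3)/2>en$, a contradiction.
\end{proof}

By the claim, $Z\cap\{t=0\}$ has a point above a one-dimensional prime of $\widehat{\mathcal I}$. Since $\mathcal A$ is of finite type over $P$, we may take its residue field $\KK$ to be a local field. We get a continuous representation of $\GG$ in which both $H_i$ are unipotent. If the image were finite, it would be a $p$-group, hence unitriangular in some basis. All invariants of positive degree would then vanish at our point, which is not the case.
\end{proof}

\section{Shapes and properties of the auxiliary Galois representations}\label{sec:shape}

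From here to the end of Section \ref{sec:fin}, we suppose that $\rho$ is a counterexample to Proposition \ref{prop:fin}. In this section we replace it by a polarized representation over $\Q$. We write $\KK=k((T))$ and $\OO=k[[T]]$, and we enlarge $\KK$ when necessary. The $p$-adic cyclotomic character is $\epsilon$, its reduction is $\omega$, and $c$ is a complex conjugation. Frobenius elements are geometric.

\subsection{A symplectic representation}

\begin{lemma}\label{lem:theta}
There is a continuous, finitely ramified, orthogonal representation $\theta$ of $G_\Q$ over $\KK$, of dimension at least $3$, with the following properties.
\begin{enumerate}
\item Every inertia group acts through elements of finite order.
\item The identity component $\mathbf H$ of the Zariski closure of the image acts absolutely irreducibly.
\item Every open subgroup of the image is topologically finitely generated and has finite abelianization.
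\end{enumerate}
\end{lemma}

\begin{proof}
The image of $\rho$ is virtually pro-$p$. Away from $p$, after a finite base change, a generator of tame inertia is conjugate to a proper power of itself. Its eigenvalues are therefore roots of unity, and it has finite order. So $\Ind_K^\Q\rho$ satisfies (1). By class field theory, (1) implies (3). In particular the infinite image of $\Ind_K^\Q\rho$ is not virtually solvable.

The identity component of its Zariski closure thus has a non-trivial adjoint semisimple quotient. Let $\mathbf H=\mathbf H_1^j$ be one $G_\Q$-orbit of simple factors. Conjugation gives a map $G_\Q\to\mathrm{Aut}(\mathbf H_1)\wr S_j$ whose Zariski closure contains $\mathbf H$. Let $V_1$ be the irreducible representation of $\mathbf H_1$ whose highest weight is the highest root. It is self-dual, and it is orthogonal because $\mathbf H_1$ is adjoint \cite[\S12]{St}. Letting pinned automorphisms fix a highest weight vector extends it to an orthogonal representation of $\mathrm{Aut}(\mathbf H_1)$. Take $\theta=V_1^{\otimes j}$.
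\end{proof}

From now on, $n=2\dim\theta$ and $m=n^2$. Below, a \emph{new} prime is an odd prime, different from $p$, that is unramified in all objects constructed before it.

Choose an imaginary quadratic field $K_1$ ramified at a new prime $\ell_1$. The character $\delta_{K_1/\Q}\,\omega^{1-n}$ is even, so it extends to a finite order id\`ele class character $\eta$ of $K_1$ with values in $\overline\F_p^\times$. After multiplying by a character $\varphi/\varphi^c$, we may assume that $\eta\neq\eta^c$ on inertia at a new split prime $\ell_2$. Then $\tau=\Ind_{K_1}^\Q\eta$ has determinant $\omega^{1-n}$ and image of order prime to $p$. The inertia groups at $\ell_1$ and $\ell_2$ generate an absolutely irreducible subgroup of that image.

The representation $x=\theta\otimes\tau$ is symplectic with multiplier $\omega^{1-n}$. A maximal stable integral lattice $\mathcal L$ satisfies $T\mathcal L^\vee\subset\mathcal L\subset\mathcal L^\vee$, and then $\mathcal L+T^{1/2}\mathcal L^\vee$ is self-dual. So we may write $x:G_\Q\to\GSp_n(\OO)$.

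\subsection{Tensoring with an induced character}
Choose the following objects in turn, all unramified at $\ell_1$ and $\ell_2$.
\begin{itemize}[leftmargin=2em]
\item An imaginary quadratic field $K_0$, split at $p$ and ramified at a new prime.
\item A totally real field $L^+$ of degree $n$, totally split at $p$, whose Galois closure has group $S_n$. Inertia at a new prime $\ell_3$ is to be generated by a transposition. Put $L=L^+K_0$.
\item An algebraic character $\psi:G_L\to\overline\Z_p^\times$ with $\psi\psi^c=\epsilon^{n-m}$. Its Hodge--Tate weights above a given embedding of $K_0$ are to differ pairwise by at least $n$. Above a new prime $\ell_4$, totally split in $L$, it is to be ramified at exactly one conjugate pair of places, where inertia has image of order two.
\end{itemize}
The fields exist by weak approximation. For $\psi$, take $\epsilon^{(n-m)/2}\varphi/\varphi^c$ for an algebraic character $\varphi$ with suitable infinity type and prescribed ramification at finitely many places \cite[\S4.1]{CHT}. Put $\sigma=\Ind_L^{K_0}\psi$. We assume that its reduction $\bar\sigma$ is defined over $k$.

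For a totally real field $F^+$, write $F=F^+K_0$. Let $\mathcal G_m$ be the group of \cite[\S2.1]{CHT}. A \emph{polarized representation} is a homomorphism $G_{F^+}\to\mathcal G_m(R)$ with multiplier $\epsilon^{1-m}$, for which $G_F$ is the preimage of the identity component. Equivalently, it is a rank $m$ representation of $G_F$ with a perfect symmetric pairing such that $\langle gu,cgc\,v\rangle=\epsilon^{1-m}(g)\langle u,v\rangle$. The group $G_{F^+}$ acts on $\ad=M_m(R)$, and it acts on the scalars through $\delta_{F/F^+}$.

The symplectic form on $x$ gives the symmetric pairing $(u,x(c)v)$. The induced representation $\sigma$ has the symmetric pairing $\sum_{g\in G_L\backslash G_{K_0}}\epsilon^{m-n}(g)f(g)f'(cgc)$. Thus
\[
X=x\otimes\bar\sigma:G_\Q\longrightarrow\mathcal G_m(\OO)
\]
is polarized. Unless another representation is indicated, $\ad$ refers to $X$.

Choose a finite Galois extension $K_\theta/\Q$, inside the field cut out by $\theta$, such that $\theta(G_{K_\theta})$ is a pro-$p$ subgroup of $\mathbf H$. Let $G_0$ be the absolute Galois group of $K_0K_\theta(\mu_{p^\infty})$ and put $\Gamma=X(G_0)$.

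\begin{lemma}\label{lem:detect}
The group $\Gamma$ is infinite, topologically finitely generated and absolutely irreducible. There are finitely many non-scalar semisimple elements $\gamma_j\in\Gamma$, each with a projector $e_j$ onto one of its eigenspaces, such that:
\begin{enumerate}
\item the $e_j$ span $M_m(\overline\KK)$;
\item a class $\kappa\in H^1(\Gamma,M_m(\KK))$ with $\tr(e_j\kappa(\gamma_j))=0$ for all $j$ is zero.
\end{enumerate}
These properties persist under finite extension of $\KK$.
\end{lemma}

\begin{proof}
The group $\Gamma_\theta=\theta(G_0)$ is open in $\theta(G_\Q)$ by Lemma \ref{lem:theta}(3), so it is Zariski dense in $\mathbf H$. Put $U=\tau\otimes\bar\sigma$ and $\Gamma_U=U(G_0)$. The inertia groups at $\ell_1,\dots,\ell_4$ lie in $G_0$. Hence $\Gamma_U$ is an extension of $S_n$ by a group of order prime to $p$ which spans $M_2\otimes(\text{diagonal matrices})$. This has three consequences.
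\begin{itemize}[leftmargin=2em]
\item $\Gamma_U$ has no quotient of order $p$, so $\Gamma=\Gamma_\theta\times\Gamma_U$.
\item The elements above the identity and the transpositions are semisimple and span $\End U$.
\item $H^1(\Gamma_U,\End U)=H^1(S_n,k^n)=\Hom(S_{n-1},k)=0$.
\end{itemize}

Let $\Omega\subset\Gamma_\theta$ consist of the non-scalar semisimple elements for which no ratio of distinct eigenvalues has order dividing $|\Gamma_U|$. Every non-empty open subset of $\Gamma_\theta$ is Zariski dense in $\mathbf H$, so $\Omega$ is dense in $\Gamma_\theta$. For $w\in\Omega$ and semisimple $u\in\Gamma_U$, the eigenprojectors of $w\otimes u$ are the products $e\otimes f$ of those of $w$ and $u$. These products span $M_m$.

Every class in $H^1(\Gamma,M_m)$ has the form $\kappa_\theta\otimes1$. Suppose that it is killed by all the functionals attached to these projectors. Some $f$ has non-zero trace. Therefore $\tr(\kappa_\theta(w)w)=0$ on $\Omega$, and so on $\Gamma_\theta$. The first order deformation defined by $\kappa_\theta$ has constant trace, so $\kappa_\theta=0$ by Carayol's theorem \cite{Car}. Both $M_m$ and $H^1$ are finite-dimensional, so finitely many projectors suffice.
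\end{proof}

Enlarge $\KK$ so that the $e_j$ are defined over it. After this, only $k$ will be enlarged. Let $\pi_j$ generate $\KK e_j\cap M_m(\OO)$. Factor the characteristic polynomial of $\gamma_j$ as $P_j^0Q_j^0$, where $P_j^0$ belongs to the image of $e_j$. Fix a basis $\beta_1,\dots,\beta_{m^2}\in\Gamma$ of $M_m(\KK)$. Choose $C_1$ such that all resultants $\mathrm{Res}(P^0_j,Q^0_j)$, and also $\det(\tr\beta_i\beta_j)$, divide $T^{C_1}$.

\subsection{A uniform bound for dual Selmer groups}
Let $K_\infty$ be the Galois extension of $\Q$ generated by $\mu_{p^\infty}$, by $K_0$, and by the fields cut out by $\theta$, $\tau$ and $\bar\sigma$.

\begin{definition}
A totally real field $F^+$ is \emph{admissible} if $F^+(\mu_{p^\infty})\cap K_\infty=\Q(\mu_{p^\infty})$.
\end{definition}

In that case $X(G_0\cap G_{F^+})=\Gamma$. The group $\Gal(K_\infty F^+/F^+)$ is finitely generated and virtually pro-$p$, so its Frattini subgroup is open. Admissibility therefore passes to all totally real extensions that are linearly disjoint from a certain finite extension of $F^+$.

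Put $\mathbb I=\KK/\OO$. Let $S$ be a finite set of places of $F^+$ containing those above the primes ramified in $K_\infty$. An index $j$ and an element $\phi\in G_0\cap G_{F^+}$ with $X(\phi)=\gamma_j$ define a functional
\begin{equation}\label{eq:functional}
H^1(G_{F^+,S},\ad(1)\otimes\mathbb I)\longrightarrow\mathbb I,\qquad \kappa\longmapsto\tr(\pi_j\kappa(\phi)).
\end{equation}

\begin{lemma}\label{lem:dual}
There is a constant $C_0$ with the following property. For every admissible $F^+$ and every such $S$, there are finitely many functionals \eqref{eq:functional} whose common kernel $\mathcal K$ is killed by $T^{C_0}$.
\end{lemma}

\begin{proof}
The cohomology group is an Artinian $\OO$-module, so it is enough to treat a class $\kappa$ killed by all the functionals. In this proof, ``bounded'' means independent of $F^+$ and $S$. Put $G'=G_0\cap G_{F^+}$.

For $h\in\ker(X|_{G'})$, comparing $\phi$ with $h\phi$ gives $\tr(\pi_j\kappa(h))=0$ for all $j$. By Lemma \ref{lem:detect}(1), a bounded power of $T$ times $\kappa|_{G'}$ is inflated from $\Gamma$. By Lemma \ref{lem:detect}(2), the common kernel of the functionals on $H^1(\Gamma,\ad\otimes\mathbb I)$ is a fixed finite group. So a bounded power of $T$ kills $\kappa|_{G'}$.

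The kernel of restriction is $H^1(G_{F^+}/G',N)$, where $N=(\ad(1)\otimes\mathbb I)^{G'}$. By irreducibility, $T^{C_1}N$ consists of scalars. By admissibility, $G_{F^+}/G'$ has a central element $\iota$ that is trivial on $K_\theta(\mu_{p^\infty})$ and non-trivial on $K_0$. It acts by $-1$ on scalars. Since $\iota-1$ kills this $H^1$ and $T^{C_1}(\iota+1)$ kills $N$, the $H^1$ is killed by $T^{C_1}$.
\end{proof}

The last argument also shows that $H^0(G_{F^+},\ad(1)\otimes\mathbb I)$ is finite. We now fix the precision:
\[
a=C_0+2C_1+1 .
\]

\section{Producing an automorphic approximation}

In this section we find an automorphic representation that is congruent to $X$ modulo $T^{2a+1}$ and lies on the same local components. Write $\Lambda=W(k)$. If $\varpi$ lies in the maximal ideal of a finite extension $\OO_E$ of $\Lambda$ and $\varpi^{2a+1}\mid p$, then $T\mapsto\varpi$ makes $\OO_E/\varpi^{2a+1}$ an $\OO$-algebra. Congruences with $x$ and $X$ are understood in this way.

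\subsection{The Dwork family at a prime dividing its degree}

\begin{proposition}\label{prop:dwork}
After enlarging $k$, there are such a pair $(E,\varpi)$, an admissible $F^+$, and a finitely ramified de Rham representation $y:G_{F^+}\to\GSp_n(\OO_E)$ with multiplier $\epsilon^{1-n}$, such that:
\begin{enumerate}
\item $y\equiv x$ and $\sigma\equiv\bar\sigma$ modulo $\varpi^{2a+1}$;
\item $Y=y\otimes\sigma$ is attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_m(\mathbb A_F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Zsigmondy's theorem, choose a prime $N_0>2n^2$, unramified in $K_\infty$, with $k\subset\F_p(\zeta_{N_0}+\zeta_{N_0}^{-1})$. Replace $k$ by the latter field. Put $N=N_0p^s$ and $M=\Q(\zeta_N)^+$. The field $M$ is admissible. Let $\lambda\mid p$ be a prime of $M$, with uniformizer $\varpi$. Its residue field is $k$ and its ramification index is $(p-1)p^{s-1}$. For large $s$, we have $\OO_\lambda/\varpi^{2a+1}=\OO/T^{2a+1}$, and $\varpi^{2a+1}$ divides a uniformizer of the coefficient field of $\sigma$. Let $E$ contain that field and $M_\lambda$.

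We recall the construction of \cite[\S\S4--5]{BLGHT}; see also \cite{Katz}. The group $\{\xi\in\mu_N^N:\prod\xi_i=1\}$ acts on the family $\sum Z_i^N=Nt\prod Z_i$ over $\mathbb A^1\setminus\mu_N$. Let $\chi$ be its character whose exponents are $n+1$ zeros and $\pm1,\dots,\pm(N-n-1)/2$. Let $w$ exchange the coordinates with opposite non-zero exponents. The projector $(e_\chi+e_{\chi^{-1}})(1+w)/2$ is self-adjoint, has coefficients in $M$ and is defined over $M$. It cuts out of $H^{N-2}((N-1-n)/2)$ a family $V$ of motives of rank $n$, with realizations at all primes of $M$, including $\lambda$. The family has the following properties.
\begin{itemize}[leftmargin=2em]
\item It is symplectic with multiplier $\epsilon^{1-n}$, and its Hodge numbers are $0,\dots,n-1$.
\item Its Betti realization is the pullback under $t\mapsto t^N$ of a hypergeometric local system. The monodromy group $\Pi$ of the latter is generated by $g_0,g_1,g_\infty$, with product one. Here $g_1$ is a transvection, $g_\infty$ is unipotent, and $g_0$ has eigenvalues $\zeta^{\pm1},\zeta^{\pm3},\dots,\zeta^{\pm(n-1)}$ for a primitive $N$-th root of unity $\zeta$.
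\end{itemize}
The geometric monodromy group $\Pi'$ of $V$ is the normal closure of $g_1$ in $\Pi$.

\begin{claim}
$\Pi'$ is dense in $\Sp_n(\OO_\lambda)$.
\end{claim}

\begin{proof}[Proof of the claim]
By Levelt's theorem, $\Pi$ is generated by two companion matrices over $\OO_M$, and it preserves an alternating form \cite{BH}. The two polynomials are coprime modulo $\lambda$, so the reduction $\overline\Pi$ is absolutely irreducible. The quotient $\overline\Pi/\overline\Pi{}'$ is generated by $g_0$, which has order $N_0$, and also by $g_\infty$, which has $p$-power order. So it is trivial. In particular, the $\Pi'$-stable lattice and the invariant form are unique up to scaling, and we may take the form to be perfect.

An irreducible subgroup of $\Sp_n(k)$ generated by transvections, with $n\geq4$ and $p$ odd, is conjugate to $\Sp_n(k')$ for a subfield $k'$ \cite{ZS}. Multiplication by $|k'|$ then preserves $\{\pm1,\pm3,\dots,\pm(n-1)\}$ modulo $N_0$. Since $N_0>2n^2$, we get $|k'|\equiv\pm1\pmod{N_0}$, so $k'=k$.

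The element $g_0^{N_0}$ is trivial modulo $\lambda$. It is non-trivial modulo $\lambda^2$, because $\zeta^{N_0}-1$ has the valuation of $\varpi$. The Lie algebra $\mathfrak{sp}_n(k)$ is perfect and is an irreducible $\F_p[\Sp_n(k)]$-module. Taking conjugates and then commutators, we find that $\Pi$ is dense in $\Sp_n(\OO_\lambda)$. That group has no non-trivial cyclic quotient, so $\Pi'$ is dense too.
\end{proof}

Consider the scheme over $M$ of symplectic isomorphisms $V_t/\lambda^{2a+1}\cong x/T^{2a+1}$. It is a smooth curve, and it is geometrically connected by the claim. It has points at every real place, since involutions with multiplier $-1$ form one conjugacy class under $\Sp_n$. By Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT}, it has a point over a totally real extension linearly disjoint from any given finite extension, hence over an admissible $F^+$. This gives $y$ and (1).

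Since $2a+1>C_1$, the representation $Y$ is absolutely irreducible on $G_{F(\mu_{p^\infty})}$, and stays so over admissible extensions. It belongs to a pure, totally odd, polarized compatible system, which is regular by the choice of $\psi$. By Patrikis--Taylor \cite[Theorem 2.1]{PT}, such a system becomes a sum of cuspidal automorphic systems over a CM extension, which can be taken linearly disjoint from a given finite extension. By irreducibility there is one summand.
\end{proof}

\subsection{Local components}
Let $S$ consist of the places of $F^+$ above the primes at which $K_\infty$ or $y$ is ramified. Make an admissible solvable base change with large completions at $S$ \cite[Lemma 4.1.2]{CHT}, and replace $S$ by the set of places above it. This preserves automorphy, and lets us assume the following.

\begin{setup}\label{setup}
The extension $F/F^+$ is unramified at all finite places. Each $v\in S$ splits in $F$, and we regard its decomposition group $G_v$ as a subgroup of $G_F$. Moreover:
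\begin{enumerate}
\item $x|_{G_v}\equiv1\pmod{T^{2a+1}}$ and $\bar\sigma|_{G_v}=1$.
\item If $v\nmid p$, then $x$ and $\sigma$ are unramified at $v$.
\item If $v\mid p$, then $\mu_p\subset F_v$, $[F_v:\Q_p]\geq n^2$, and $y|_{G_v}$ is semistable. Also $\sigma|_{G_v}$ is a sum of unramified twists of characters $\epsilon^{a_i}$, with $a_i-a_{i+1}\geq n$.
\end{enumerate}
\end{setup}

Let $[-h,h]$ contain the Hodge--Tate weights of $Y$. For $v\in S$, let $A_v$ be the universal lifting ring over $\Lambda$ of the trivial representation of $G_v$ of dimension $m$. If $v\mid p$, replace it by Kisin's quotient for semistable lifts with weights in $[-h,h]$. Put $A=\widehat\bigotimes_{v\in S}A_v$.

Local-global compatibility \cite{Cara} shows that the Weil--Deligne representations of $Y$ are generic. So $Y$ is a regular point of $A[1/p]$ \cite[\S1.2]{All}, and it lies on a unique irreducible component $\Spec A_1$ of $\Spec A$. We take $A_1$ to be a domain. By \cite{Kis} and \cite[\S1.3]{BLGGT},
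\begin{equation}\label{eq:dimA}
\dim A_1=1+m^2|S|+[F^+:\Q]\,m(m-1)/2 .
\end{equation}

\begin{proposition}\label{prop:local}
The representations $X|_{G_v}$, for $v\in S$, define a homomorphism $A_1\to\OO$.
\end{proposition}

\begin{proof}
We vary the second factor of $y\otimes\sigma$. For $v\nmid p$, let $\mathcal N_v$ be the power series ring over $\OO_E$ classifying unramified lifts of the trivial representation of dimension $n$. For $v\mid p$, order the basis as in Set-up \ref{setup}(3). Let $\mathcal N_v$ classify the upper triangular lifts whose $i$-th diagonal character is an unramified twist of $\epsilon^{a_i}$.

We first check that $\mathcal N=\widehat\bigotimes\mathcal N_v$ is a domain of characteristic zero; compare \cite{Ger,Th15}. Let $v\mid p$. The maximal pro-$p$ quotient of $G_v$ is a Demushkin group. So $\mathcal N_v$ is cut out of a power series ring by $n(n-1)/2$ equations. Modulo $\m_E$, these equations have no linear terms. Their quadratic terms are the entries of $u\cup u$, where $u$ is an upper triangular matrix of classes in $H^1$ with unramified diagonal. Choose hyperbolic pairs $(e_0,f_0)$ and $(e_{ij},f_{ij})_{j\geq i+2}$ in $H^1(G_v,\F_p)$, mutually orthogonal, with $e_0$ unramified. Consider the linear subspace
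\[
u=e_0\sum_i b_iE_{ii}+f_0\sum_i(b_i-b_{i+1})E_{i,i+1}+\sum_{j\geq i+2}z_{ij}\,(e_{ij}E_{i,i+1}+f_{ij}E_{i+1,j}),\qquad b_1=0 .
\]
It has dimension $n(n-1)/2$. On it,
\[
u\cup u=\sum_i(b_i-b_{i+1})^2E_{i,i+1}+\sum_{j\geq i+2} z_{ij}^2E_{ij},
\]
which vanishes only at the origin. So the equations form a regular sequence modulo $\m_E$, and $\mathcal N$ is flat over $\OO_E$.

At a point of characteristic zero, obstructions lie in the $H^2$ of the strictly upper triangular matrices. This group vanishes because $a_i-a_j\geq2$ for $i<j$. Hence $\mathcal N[1/p]$ is regular. Conjugation by $\mathrm{diag}(z^n,\dots,z)$, for $z$ in the closed unit disc, joins each point to a diagonal one. The diagonal points form a polydisc. So $\Spec\mathcal N[1/p]$ is connected, and $\mathcal N$ is a domain.

For $v\mid p$, the points of $\mathcal N_v[1/p]$ are ordinary, hence semistable \cite{PR}. Thus $(\sigma'_v)\mapsto(y|_{G_v}\otimes\sigma'_v)$ defines a map $\Spec\mathcal N\to\Spec A$. Its image is irreducible and contains $Y$, so it lies in $\Spec A_1$.

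The inertia image in $x|_{G_v}$ is a torsion pro-$p$ group, hence unipotent. So $x|_{G_v}$ is a successive extension of unramified characters over a finite extension $\OO'$ of $\OO$. It is therefore $\GL_n(\OO')$-conjugate to an $\OO'$-point $x'_v$ of $\mathcal N_v$. As $y|_{G_v}$ is residually trivial, $(1\otimes x'_v)_v$ is a point of $A_1$. Exchanging the two tensor factors shows that it is conjugate under $\prod_v\GL_m(\OO')$ to $(x|_{G_v}\otimes1)_v=(X|_{G_v})_v$.

It remains to see that the ideal of $A_1/p$, in the power series ring on the matrix entries, is stable under the algebraic group $\prod_v\GL_m$. It is stable under the formal group, which preserves irreducible components. Modulo any power of the maximal ideal, its stabilizer is a closed subgroup scheme containing the formal group. That subgroup is the whole group.
\end{proof}

\section{Patching}

In this section we construct an irreducible patched family through $Y$, and show that it cannot contain $X$.

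\subsection{Patched Galois groups}
Choose $r$ functionals as in Lemma \ref{lem:dual}, given by elements $\phi_1,\dots,\phi_r$. Relabel so that $\phi_i$ corresponds to $\gamma_i,e_i,\pi_i,P_i^0,Q_i^0$. Let $L_0/F^+$ be cut out by $X\bmod T$ and $\mu_p$. For a finite set $Q$ of places, let $H_Q$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L_0$ unramified outside $S\cup Q$. Then $X$, $Y$ and $\epsilon$ factor through $H=H_\emptyset$.

For each $\nu\geq1$, choose distinct places $q_{1,\nu},\dots,q_{r,\nu}\notin S$, split in $F$ and with norms $\equiv1\pmod{p^\nu}$. We require their Frobenius elements $\Phi_{i,\nu}$ to tend to $\phi_i$ in $H$. Let $\Sigma_{i,\nu}$ generate tame inertia at $q_{i,\nu}$, and write $H_\nu$ for the corresponding group $H_Q$.

Fix a finite subset of $G_{F^+}$ that generates $H$ topologically. We include in it $c$, lifts of the $\beta_j$, and topological generators of each $G_v$ with $v\in S$. Let $\FF$ be the free profinite group on this subset and on further letters $\Phi_i,\Sigma_i$. The evident maps $\FF\to H_\nu$ are surjective, by the Frattini argument. Their composites to $H$ converge to the map with $\Phi_i\mapsto\phi_i$ and $\Sigma_i\mapsto1$. We use this limit to view $X$, $Y$ and $\epsilon$ as defined on $\FF$. Let $\FF'\subset\FF$ be the subgroup of index two corresponding to $F$.

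Fix a non-principal ultrafilter. Limits and the words ``almost all'' refer to it. The limit of a sequence of closed subgroups or ideals is the set of limits of sequences of their elements. Put
\[
H_\infty=\FF\big/\lim\ker(\FF\to H_\nu).
\]
By compactness, a finite quotient of $H_\infty$ is a quotient of $H_\nu$ for almost all $\nu$. The same principle holds for ideals. The groups $G_v$, for $v\in S$, map to $H_\infty$.

\subsection{Hecke modules}
Take a totally definite unitary group in $m$ variables for $F/F^+$ that is quasi-split at all finite places. It exists because $4\mid m$, and $\pi$ descends to it \cite{Lab}. Take a level at which $\pi$ contributes and which is hyperspecial outside $S$, Iwahori above $p$, and of pro-order prime to $p$ at the other places of $S$. We use integral algebraic modular forms of the weight of $\pi$, regarded as $\Lambda$-modules.

At $q=q_{i,\nu}$, we use the levels of \cite[\S5]{Th12}. Let $U_0$ be the parahoric subgroup of type $(m-\deg P_i^0,\deg P_i^0)$. Let $U_1$ be the kernel of the map $U_0\to\Z/p^\nu$ given by the determinant of the second block. Let $\delta_i$ be the diamond operator corresponding to $\Sigma_{i,\nu}$. The positive double cosets from the second block commute with each other and with $\delta_i$. Scaled by signs and powers of $\mathrm Nq$, they are the coefficients of a monic polynomial $P_i$, the Hecke polynomial of that block for $\Phi_{i,\nu}$.

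\begin{lemma}\label{lem:hecke}
Let $\Pi$ be an irreducible generic representation of $\GL_m(F_q)$. Let $f$ be the characteristic polynomial of $\Phi_{i,\nu}$ on its Langlands parameter. For every eigensystem on $\Pi^{U_1}$, we have $f=P_iQ_i$ for some $Q_i$.

Suppose that $P_i(z)$ is prime to $Q_i(\mathrm Nq^{\,j}z)$ for $j=-1,0,1$. Then the generalized eigenspace is a line, and the parameter is $R_1\oplus R_2$ with zero monodromy. Here $R_1$ is unramified with Frobenius polynomial $Q_i$, while $R_2$ has Frobenius polynomial $P_i$ and $\Sigma_{i,\nu}$ acts on it by $\delta_i$.

If $\Pi$ is unramified, every monic divisor of $f$ of the right degree occurs as $P_i$, with $\delta_i=1$.
\end{lemma}

\begin{proof}
The space $\Pi^{U_1}$ maps isomorphically, and equivariantly, onto the corresponding invariants of the Jacquet module \cite{MP}. So an eigensystem comes from a constituent $\Pi_1\boxtimes\Pi_2$, with $\Pi_1$ unramified and $\Pi_2$ a twist of an unramified representation. This gives the factorization.

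Under the coprimality condition, the two cuspidal supports are disjoint and unlinked. Then $\Pi$ is irreducibly induced from generic representations with these supports. By the geometric lemma, their product is the only constituent with these supports, and it occurs once. So $\Pi_1$ and $\Pi_2$ are generic, and they have zero monodromy. The last assertion is the geometric lemma for a principal series.
\end{proof}

Put $S_\infty=\Lambda[[s_1,\dots,s_r]]$, $\delta_i=1+s_i$ and $\fa=(s_1,\dots,s_r)$. Let $R^{\mathrm{ps}}$ be the universal deformation ring of the determinant of $X\bmod T$ on $\FF'$ \cite{Che}, and let $\mathrm t$ be its trace. Adjoin to $R^{\mathrm{ps}}\widehat\otimes S_\infty$ the coefficients of universal monic lifts $P_i$ of $P^0_i\bmod T$. Write the result as a quotient of
\[
\PP=S_\infty[[Z_1,\dots,Z_b]].
\]
We use the same symbols for elements of this quotient and for lifts to $\PP$.

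Let $M_\nu$ be the module of forms of level $U_1$ at all $q_{i,\nu}$, localized at the maximal ideal given by these residual data. It is a $\PP$-module, finite free over $S_\infty/(\delta_i^{p^\nu}-1)$. The quotient $M_\nu/\fa$ is the corresponding module of level $U_0$. The rank of $M_\nu$ need not be bounded in $\nu$.

Let $Q_i$ be the Euclidean quotient of the characteristic polynomial of $\Phi_i$ by $P_i$. Put
\[
\fd_\nu=\det\big(\mathrm t(\beta_j\beta_l)\big)\prod_{i=1}^r\prod_{j=-1}^{1}\mathrm{Res}\big(P_i(z),Q_i(\mathrm Nq_{i,\nu}^{\,j}z)\big),\qquad \fd=\lim\fd_\nu .
\]
Call an eigensystem of $\PP$ on $M_\nu\otimes\overline\Q_p$ \emph{good} if it does not kill $\fd_\nu$. Its Galois representation is then irreducible, so its base change is cuspidal and Lemma \ref{lem:hecke} applies. Let $I_\nu$ be the intersection of the kernels of the good eigensystems, and put $I=\lim I_\nu$. For any irreducible $\Pi$, we have $\dim\Pi^{U_1}\leq m!$. Hence, with $e=(m!)^r$,
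\begin{equation}\label{eq:ann}
\fd_\nu^{\,e}I_\nu M_\nu=0 .
\end{equation}

We single out two points of $\PP$. Both kill $\fa$ and neither kills $\fd$.
\begin{itemize}[leftmargin=2em]
\item $\bx:\PP\to\OO$ is given by $X$ and the polynomials $P_i^0$.
\item $\by:\PP\to\OO_E$ is given by $Y$ and, for each $i$, the factor of the characteristic polynomial of $Y(\phi_i)$ that is congruent to $P_i^0$ modulo $\varpi^{2a+1-C_1}$. This factor exists by Hensel's lemma.
\end{itemize}
Replacing $\phi_i$ by $\Phi_{i,\nu}$ gives points $\by_\nu\to\by$. For large $\nu$, they are good eigensystems on $M_\nu/\fa$. Hence $\by(I)=0$.

\begin{lemma}\label{lem:galois}
Let $R$ be a complete Noetherian local $E$-algebra with residue field $E$. Let $\PP/I\to R$ be a $\Lambda$-algebra map lifting $\by$. Then its determinant comes from a polarized representation $\varrho:H_\infty\to\mathcal G_m(R)$ lifting $Y$, and
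\begin{equation}\label{eq:TW}
\det(z-\varrho(\Phi_i))=P_iQ_i,\quad (\varrho(\Sigma_i)-1)P_i(\varrho(\Phi_i))=0,\quad (\varrho(\Sigma_i)-\delta_i)Q_i(\varrho(\Phi_i))=0 .
\end{equation}
The restrictions of $\varrho$ to the $G_v$ define a map $A\to R$.
\end{lemma}

\begin{proof}
Since $Y$ is absolutely irreducible, the determinant comes from a representation of $\FF'$, unique up to conjugation \cite[Theorem 2.22]{Che}. A linear relation $\sum c_j\varrho(g_j)=0$ is equivalent to the relations $\sum c_j\mathrm t(g_jg)=0$ for all $g$. Relations of the latter kind pass from the $I_\nu$ to $I$. So $\varrho$ factors through $H_\infty$, satisfies \eqref{eq:TW}, and satisfies $\varrho^c\cong\varrho^\vee\epsilon^{1-m}$. By Schur's lemma, a pairing lifting that of $Y$ is symmetric.

For semistability at $v\mid p$, we may assume that $R$ is Artinian. Let $R_0$ be the image of $\PP$, a finite $\Z_p$-algebra. Let $\mathcal L$ be the $R_0$-span of the translates of $\mathrm t:\FF'\to R_0$. It is a lattice with $\mathcal L\otimes_{R_0}R\cong\varrho^{\oplus m}$. For each $j$, the map $\PP\to R_0/p^j$ kills $I_\nu$ for almost all $\nu$. So the image of $\mathcal L$ in the functions modulo $p^j$ is a quotient of the analogous module over $\PP/I_\nu$. That module is a lattice in a semistable representation with weights in $[-h,h]$. These images are cofinal among the $\mathcal L/p^{j'}$. Liu's theorem \cite{Liu} says that a lattice whose finite quotients all arise in this way is semistable with weights in the same interval.
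\end{proof}

\begin{lemma}\label{lem:etale}
There are $F_1,\dots,F_b\in I$ with $\by(\det(\partial F_j/\partial Z_l))\neq0$.
\end{lemma}

\begin{proof}
We must show that every lift $\PP/(I+\fa)\to E[\varepsilon]$ of $\by$ is constant. Let $\varrho$ be its representation. By \eqref{eq:TW}, $\varrho(\Sigma_i)=1$ for all $i$. So each finite quotient of its image factors through $\FF\to H_\nu\to H$ for almost all $\nu$. Only finitely many homomorphisms from $H$ to a given finite group exist. Therefore $\varrho$ factors through the limit map $\FF\to H$.

Thus $\varrho$ is a deformation of $Y$ that is unramified outside $S$ and semistable above $p$. By genericity, its class lies in $H^1_f(F^+,\ad Y)$. Thorne \cite{Th22}, extending \cite{NT}, proves that this group vanishes for a regular algebraic, polarizable, cuspidal representation whose Galois representation is irreducible on $G_{F(\mu_{p^\infty})}$. So the determinant is constant. The coprime factorizations $P_iQ_i$ are then constant too.
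\end{proof}

Multiply the $F_j$ by $\fd^{\,e}$. By \eqref{eq:ann}, they are now limits of elements $F_{j,\nu}$ annihilating $M_\nu$. The ring $\PP/(F_1,\dots,F_b)$ is formally \'etale over $S_\infty$ at $\by$. Let $B=\PP/\mathfrak p$ be its unique irreducible component through $\by$, with $\mathfrak p$ prime. The completion of $B\otimes_\Lambda E$ at $\by$ is $E[[s_1,\dots,s_r]]$.

\begin{proposition}\label{prop:bez}
We have $I\subset\mathfrak p$ and $\bx(\mathfrak p)\neq0$.
\end{proposition}

\begin{proof}
For $f\in\PP$, write $f(Z)$ for its image in $B[[Z]]$ and $f(z)$ for its image in $B$. Divided differences give
\[
F_{j,\nu}(Z)-F_{j,\nu}(z)=\sum_l c_{jl,\nu}\,(Z_l-z_l),\qquad \Delta_\nu:=\det(c_{jl,\nu})\in B[[Z]].
\]
Fix $N\geq1$. For almost all $\nu$, the module $M_\nu\otimes_{S_\infty}B/\m_B^N$ is free over $B/\m_B^N$ and is killed by all $F_{j,\nu}(Z)$ and $F_{j,\nu}(z)$. By Cramer's rule, on this module
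\begin{equation}\label{eq:bez}
f(Z)\Delta_\nu=f(z)\Delta_\nu\qquad\text{for all }f\in\PP .
\end{equation}
Let $\fc_\nu\subset B$ be generated by the $\delta_i^{p^\nu}-1$ and the matrix entries of $\Delta_\nu$ on $M_\nu\otimes_{S_\infty}B$. Put $\fc=\lim\fc_\nu$. After applying $\by$ to $B$, the operator $\Delta_\nu$ has the eigenvalue obtained by evaluating $Z$ at $\by_\nu$. This eigenvalue tends to the non-zero Jacobian of Lemma \ref{lem:etale}. So some entry has bounded valuation at $\by$, and $\fc\neq0$.

Suppose that $f_\nu\to f$ and that $f_\nu M_\nu\subset\fa'M_\nu$ for an ideal $\fa'$ of $S_\infty$. Comparing entries in \eqref{eq:bez} gives $f(z)\fc\subset\fa'\fc+\m_B^N$ for all $N$. Hence $f(z)\fc\subset\fa'\fc$. Since $B$ is a domain, the determinant trick gives
\begin{equation}\label{eq:rad}
f(z)\in\sqrt{\fa'B}.
\end{equation}
Taking $\fa'=0$ and using \eqref{eq:ann}, we get $\fd^{\,e}I\subset\mathfrak p$, and so $I\subset\mathfrak p$.

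Now let $\gamma\in\FF'$ be a word not involving the $\Phi_i$ or $\Sigma_i$. Choose a monic $f_\gamma\in\Lambda[z]$ that kills $\mathrm t(\gamma)$ on the forms without auxiliary level. By Lemma \ref{lem:hecke}, a good eigensystem on $M_\nu/\fa$ is unramified at every $q_{i,\nu}$. So $\fd_\nu^{\,e}f_\gamma(\mathrm t(\gamma))M_\nu\subset\fa M_\nu$. If $\bx(\mathfrak p)=0$, then \eqref{eq:rad} gives $f_\gamma(\tr X(\gamma))=0$, that is, $\tr X(\gamma)\in k$. By density, all traces of $\Gamma$ lie in $k$. But $\gamma\mapsto(\tr\gamma\beta_j)_j$ is injective and $\Gamma$ is infinite. This is a contradiction.
\end{proof}

\section{Proof of Proposition \ref{prop:fin}}\label{sec:fin}

We show that $\bx(\mathfrak p)=0$, contradicting Proposition \ref{prop:bez}. Put
\[
g=r+m^2-m^2|S|-[F^+:\Q]\,m(m-1)/2 .
\]
For a finite $\OO/T^{2a}$-module $N$ and large $\nu$, let $\mathcal Z_\nu(N)$ be the group of cocycles $\kappa:H_\nu\to\ad\otimes N$ that vanish on all $G_v$, $v\in S$, and satisfy $\kappa(\Sigma_i)\in\pi_i\otimes N$. The \emph{coordinates} of $\kappa$ are the matrix entries of its values on the letters of $\FF$.

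\begin{claim}\label{cl:coord}
There is a set $\mathcal J$ of $g$ coordinates with the following property. For almost all $\nu$ and all $N$, an element of $\mathcal Z_\nu(N)$ whose coordinates in $\mathcal J$ vanish is killed by $T^{C_0}$.
\end{claim}

\begin{proof}
The conditions are linear in the coordinates. So $\mathcal Z_\nu(N)=\Hom(\Omega_\nu,N)$ for an $\OO/T^{2a}$-module $\Omega_\nu$ generated by the coordinates.

Take $N=\OO/T^j$ with $j\leq2a$. The $G_v$ act trivially on $\ad\otimes N$. So $\mathcal Z_\nu(N)$ is the group of cocycles of a Selmer group with zero local conditions at $S$. The local condition at $q_{i,\nu}$ contains the unramified classes with index $|N|$. Its annihilator consists of the unramified classes with $\tr(\pi_i\kappa(\Phi_{i,\nu}))=0$. For large $\nu$, the dual Selmer group is therefore the preimage of $\mathcal K[T^j]$ in $H^1(G_{F^+,S},\ad(1)\otimes N)$. As $H^0(\ad(1)\otimes\mathbb I)$ is finite, this preimage has order $|\mathcal K[T^j]|\cdot|H^0(\ad(1)\otimes N)|$. At a real place, the invariants of $\ad$ have rank $m(m-1)/2$. The Greenberg--Wiles formula now gives
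\[
|\mathcal Z_\nu(\OO/T^j)|=|k|^{gj}\,|\mathcal K[T^j]|\qquad(j\leq2a).
\]
Since $T^{C_0}\mathcal K=0$ and $2a>C_0$, it follows that $g\geq0$ and $\Omega_\nu\cong(\OO/T^{2a})^g\oplus\mathcal K$. Choose $g$ coordinates that project to a basis of the free summand. Their span contains $T^{C_0}\Omega_\nu$. There are finitely many choices, so one of them works for almost all $\nu$.
\end{proof}

Let $\Xi$ be a generic $m\times m$ matrix, and put
\[
\DD=E[[s_1,\dots,s_r,\ \Xi,\ T-\varpi]],\qquad \dim\DD=r+m^2+1 .
\]
Lemma \ref{lem:galois}, applied to $\PP/I\to B\to E[[s_1,\dots,s_r]]$, gives a polarized representation. Conjugate it by $1+\Xi$, and pair the result with $X$. We obtain $\varrho:H_\infty\to\mathcal G_m(\DD\times\OO)$. We also have a map $\PP\to\DD\times\OO$ whose second component is $\bx$.

For each letter $\gamma$, choose a lift $\widetilde X(\gamma)\in\mathcal G_m(\Lambda[[T]])$ of $X(\gamma)$ with multiplier $\epsilon^{1-m}(\gamma)$. Write $\varrho(\gamma)=(1+u_\gamma)\widetilde X(\gamma)$. Choose also monic lifts $\widetilde P_i,\widetilde Q_i$ of $P_i^0,Q_i^0$. Consider two finite lists of elements of $\DD\times\OO$:
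\begin{enumerate}[label=(\roman*)]
\item $T$, $p/T^{2a}$, the entries of $(\varrho(\gamma)-1)/T^{2a}$ for the letters in the $G_v$, and the entries of the $u_\gamma/T^{2a}$ indexed by $\mathcal J$;
\item all entries of the $u_\gamma/T^a$, the $s_i/T^a$, and the coefficients of $(P_i-\widetilde P_i)/T^a$ and $(Q_i-\widetilde Q_i)/T^a$.
\end{enumerate}
By Proposition \ref{prop:dwork} and Set-up \ref{setup}, each of them maps into $\m_E$ at the closed point of $\DD$, and into $T\OO$ in the second factor. So they define a map from a power series ring over $\Lambda$ to $\DD\times\OO$. Let $R$ be its image. It is a complete Noetherian local ring with residue field $k$, in which $T$ is not a zero-divisor. Both $\varrho$ and $\PP\to\DD\times\OO$ are defined over $R$.

\begin{claim}\label{cl:gen}
The elements of (ii) lie in $TR$. Hence $R$ is topologically generated by (i).
\end{claim}

\begin{proof}
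Let $\overline R$ be a finite quotient of $R/T^{2a}$. It is an $\OO$-algebra, and $N=T^a\overline R$ has square zero. Over $\overline R$ we have $\varrho=(1+\kappa)X$, for a cocycle $\kappa$ with values in $\ad\otimes N$. This cocycle factors through $H_\nu$ for almost all $\nu$. It vanishes on the $G_v$, and its coordinates in $\mathcal J$ vanish.

Equations \eqref{eq:TW} become $\kappa(\Sigma_i)P_i^0(\gamma_i)=0$ and $(\kappa(\Sigma_i)-s_i)Q_i^0(\gamma_i)=0$. Writing $T^{C_1}$ as a combination of $P_i^0$ and $Q_i^0$, we get
\[
T^{C_1}\kappa(\Sigma_i)=s_i\cdot(T^{C_1}e_i)\in\pi_i\otimes N .
\]
So $T^{C_1}\kappa\in\mathcal Z_\nu(N)$, and $T^{C_0+C_1}\kappa=0$ by Claim \ref{cl:coord}. The idempotent $e_i$ has an entry of non-positive valuation, so $T^{C_0+C_1}s_i=0$ as well. By the first equation of \eqref{eq:TW}, $T^{C_0+C_1}$ kills $P_i^0(Q_i-Q_i^0)+Q_i^0(P_i-P_i^0)$. Hence $T^{C_0+2C_1}=T^{a-1}$ kills $P_i-P_i^0$ and $Q_i-Q_i^0$.

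This holds for every $\overline R$. So each numerator $f$ in (ii) satisfies $T^{a-1}f\in T^{2a}R$, that is, $f\in T^{a+1}R$.
\end{proof}

Let $\m$ be the maximal ideal of $A_1$. Let $\widetilde A$ be the completion of the ring $A_1[T,\m T^{-2a}]\subset A_1[T^{\pm1}]$ at the maximal ideal $(T,\m T^{-2a})$.

\begin{claim}\label{cl:rees}
$\widetilde A$ is a domain of dimension $\dim A_1+1$.
\end{claim}

\begin{proof}
Before completion, the ring is an excellent $\Z$-graded domain of that dimension, with degree zero part $A_1$. Its normalization is finite and graded. The degree zero part of the normalization is a domain finite over $A_1$, hence local. The fibre of the normalization over our maximal ideal is a finite-dimensional graded $k$-algebra. Its homogeneous elements of non-zero degree are nilpotent, so it is local. Thus our local ring is excellent and unibranch, and its completion is a domain.
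\end{proof}

The local restrictions of $\varrho$ give a map $A\to\DD$. It factors through $A_1$, because $\DD$ is a domain whose closed point is $Y$. Together with Proposition \ref{prop:local}, this gives a map $A_1\to R$ sending $\m$ into $T^{2a}\m_R$. It extends to $\widetilde A$. Let $R_1$ be the image of $R$ in $\DD$. By Claim \ref{cl:gen}, we have surjections
\begin{equation}\label{eq:surj}
\widetilde A[[w_1,\dots,w_g]]\twoheadrightarrow R\twoheadrightarrow R_1 .
\end{equation}
By Claim \ref{cl:rees} and \eqref{eq:dimA}, the first ring is a domain of dimension $r+m^2+2$.

A tangent vector of $\DD$ that kills $R_1$ kills $T$, the $s_i$ and $\varrho$. Since $H^0(G_{F^+},\ad Y)=0$, it also kills $\Xi$. So the completion of $R_1\otimes_\Lambda E$ at the closed point of $\DD$ surjects onto $\DD$. Therefore
\[
\dim R_1\geq\dim\DD+1=r+m^2+2 .
\]
Both maps in \eqref{eq:surj} are thus isomorphisms. In particular $\bx:\PP\to R\to\OO$ factors through $R_1\subset\DD$. Since $\mathfrak p$ maps to zero in $\DD$, we get $\bx(\mathfrak p)=0$. This contradiction proves Proposition \ref{prop:fin}. \qed

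\section{Proofs of Theorems \ref{thm:free} and \ref{thm:def}}

\begin{proof}[Proof of Theorem \ref{thm:def}]
Put $\Delta=\df(\GG)-1$ and suppose that $\Delta>d/2$. Then $\GG$ is infinite. Let $U$ be an open normal subgroup of index $j$, with fixed field $K_U$. By the Reidemeister--Schreier process, $\df(U)\geq\Delta j+1$.

For $v\mid p$, let $D_v\subset\GG$ be a decomposition group. A place $w\mid v$ of $K_U$ has local degree $d_w=d_v[D_v:D_v\cap U]$. By local class field theory, its decomposition group $D_w\subset U$ is generated by $d_w+2$ elements.

Suppose that some $D_v$ is open. For $U\subset D_v$ we have $D_w=U$, so
\[
\Delta j+1\leq \frac{d_v\,j}{[\GG:D_v]}+2 .
\]
Letting $j\to\infty$ gives $\Delta\leq d_v/[\GG:D_v]$. This is at most $d/2$ by \ref{dec}, a contradiction.

So every $D_v$ has infinite index. Put $e_w=0$ if $D_w$ is trivial, and $e_w=d_w+2$ otherwise. Let $U$ shrink to the identity. If $D_v$ is finite, the $e_w$ with $w\mid v$ are eventually zero. If $D_v$ is infinite, there are $o(j)$ places above $v$. Hence
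\[
\sum_{w\mid p}e_w\leq dj+o(j),\qquad\max_{w\mid p}e_w=o(j),
\]
where the second estimate uses that the $D_v$ have infinite index. We can therefore divide the $p$-adic places of $K_U$ into two sets, on each of which $\sum e_w\leq dj/2+o(j)$. For small $U$, this is at most $\Delta j-1\leq\df(U)-2$.

Let $H_1$ and $H_2$ be generated by the groups $D_w$ from the two sets. Proposition \ref{prop:two} gives a representation of $U$ over a local field of characteristic $p$, with infinite image, in which every $D_w$ is unipotent. Unipotent matrices in characteristic $p$ have finite order. This contradicts Proposition \ref{prop:fin} for $K_U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $\GG$ be a free pro-$p$ Galois group over $K$. Its open subgroups have torsion-free abelianizations, and $\Z_p$-extensions are unramified outside $p$. So the extension is unramified outside $p$. In particular $\GG$ has finite rank, which equals its deficiency. If \ref{dec} holds, Theorem \ref{thm:def} applies, since $d=2r_2$.

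Otherwise $\GG$ is a quotient of $G_{K_v}$ for a place with $d_v>d/2$, and $\mu_p\subset K_v$ by \ref{loc}. The cup product on $H^1(G_{K_v},\F_p)$, a space of dimension $d_v+2$, is then non-degenerate. The subspace $H^1(\GG,\F_p)$ is isotropic because $H^2(\GG,\F_p)=0$. So the rank of $\GG$ is at most $d_v/2+1\leq r_2+1$.
\end{proof}

\section{Limitations of unipotent local conditions}\label{sec:lim}

Let $K$ be totally imaginary and $p$ odd. The proofs above leave exactly one configuration for a free pro-$p$ extension of rank greater than $r_2+1$. There must be a place $v$ with $d_v>r_2$ and $\mu_p\not\subset K_v$ that does not decompose at all in the extension.

Proposition \ref{prop:fin}, applied to representations of $\GG$, cannot exclude this. Suppose that $D_v=\GG$. Then the inertia group at $v$ is normal in $\GG$, with procyclic quotient. Any representation of $\GG$ in which it acts unipotently has solvable image, and such representations are already controlled by class field theory. One would need a local condition at $v$ that allows irreducible representations.

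If $K$ has real places, Theorem \ref{thm:def} gives $d/2+1$, which is larger than the expected $r_2+1$. Proposition \ref{prop:two} makes no use of complex conjugation, and so it cannot see the difference. Finally, we have used throughout that $p$ is odd.

\end{document}
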